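\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newtheorem{corollary}{Corollary}

\newcommand{\eps}{\varepsilon}
\newcommand{\CAP}{\mathrm{CAP}}
\newcommand{\TAP}{\mathrm{TAP}}
\newcommand{\CacAP}{\mathrm{CacAP}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calN}{\mathcal{N}}
\DeclareMathOperator{\opt}{opt}
\DeclareMathOperator{\ex}{ex}
\DeclareMathOperator{\loss}{loss}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\net}{net}

\title{Below $5/4$ for Connectivity Augmentation:\\ a Reduction to Set Packing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
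\noindent In the \emph{Connectivity Augmentation} Problem ($\CAP$) one has to raise the edge connectivity of a graph by one, using as few edges as possible from a given list of candidates (\emph{links}). The problem is equivalent to its restriction to cacti ($\CacAP$) and contains \emph{Tree Augmentation} ($\TAP$). The first approximation factor below $2$ was $1.91$ [Byrka, Grandoni and Jabal Ameli'20], and the best known one is $1.393$ [Cecchetto, Traub and Zenklusen'21]. For $\TAP$, a factor $4/3$ was announced recently [Kortsarz'26].

We give a polynomial-time $(\frac54-10^{-6})$-approximation for $\CAP$, and so also for $\TAP$. After a known reduction to instances made of small blocks, we express what can be saved by sharing links between blocks as a packing of sets of size at most $5$, over a ground set that the blocks choose. We optimize the ground set and the packing together by local search, guided by prices that are learned over repeated runs. This essentially yields the factor $5/4$. A second solution, built from one maximum matching, takes us strictly below it.
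\end{abstract}

\section{Introduction}

\emph{Survivable network design} asks for inexpensive networks that stay connected when some of their edges fail. Often a network is already in place, and the task is to reinforce it.

The \emph{Connectivity Augmentation Problem} ($\CAP$) is the simplest question of this kind. Its input is a $k$-edge-connected graph $G=(V,E)$ together with a set $L$ of candidate edges, called \emph{links}. One looks for a smallest $OPT\subseteq L$ whose addition makes $G$ $(k+1)$-edge-connected. By the representation of minimum cuts due to Dinitz et al.~\cite{DKL76}, it suffices to treat the case where $k=2$ and $G$ is a cactus\footnote{A connected graph each of whose edges lies on exactly one cycle. Two parallel edges count as a cycle.}. This is the \emph{Cactus Augmentation Problem} ($\CacAP$).

If all cycles have length $2$ we obtain the \emph{Tree Augmentation Problem} ($\TAP$), which corresponds to $k=1$. Here a long line of work, including \cite{A19,EFKN09,FGKS18,GKZ18,KN16}, lowered the factor from $2$ \cite{FJ81} to $1.458$.

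For general cacti, Byrka, Grandoni and Jabal Ameli \cite{BGJ20} were the first to beat $2$. They obtained $2\ln 4-\frac{967}{1120}+\eps<1.91$ through a reduction to Steiner tree. Cecchetto, Traub and Zenklusen \cite{CTZ21} then achieved $1.393$, which to our knowledge is still the best factor for $\CAP$. Better factors concern special cases: $1.29$ when all links join two leaves \cite{CTZ24}, and $4/3$ for $\TAP$ in a recent preprint of Kortsarz \cite{K26}.

\subsection{Our Results and Techniques}

We improve on all of these factors.

\begin{theorem}\label{thr:main}
$\CacAP$ admits a polynomial-time $\left(\frac54-10^{-6}\right)$-approximation algorithm.
\end{theorem}

\begin{corollary}
$\CAP$ and $\TAP$ admit polynomial-time $\left(\frac54-10^{-6}\right)$-approximation algorithms.
\end{corollary}
\begin{proof}
$\TAP$ is a special case of $\CAP$, and the reduction from $\CAP$ to $\CacAP$ given by \cite{DKL76} preserves approximation factors.
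\end{proof}

We start from a reduction of \cite{CTZ21}, which builds on \cite{A19,GKZ18}. It lets us assume that the cactus consists of \emph{blocks} attached to a common root, each with a constant number of \emph{terminals} (nodes of degree $2$). A single block can be solved exactly, but solving the blocks separately pays twice for links that join two of them. The rewiring technique of \cite{GKZ18}, refined in \cite{CTZ21}, samples the block solutions from an LP and then uses a matching to recover part of this loss. We keep the idea of recovering the loss by a matching, and change it in three ways.

\begin{enumerate}\itemsep0pt
\item A link between two blocks need not end at terminals. We then group it with a few other links of $OPT$ so that the group serves a small set of demands, nearly all of which are indexed by terminals. The matching becomes a set packing.
\item We do not round an LP. A local search changes the demands of one block together with a constant number of sets of the packing. A set of the optimum contributes to its guarantee even if one of its demands is currently missing.
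\item We put prices on the demands and update them by online gradient descent. In effect, this allows us to pretend that a terminal is a demand with the same probability $p$ in our solution and, independently, in the optimum. In the critical case the terminal then causes a loss of $p(1-p)/2\le 1/8$, while it accounts for half a link of $OPT$. This is the source of the factor $5/4$.
\end{enumerate}
In that critical case, a maximum matching on the terminals gives a better solution, and this accounts for the last $10^{-6}$.

Several tools come from earlier work. Crediting the optimum for link ends at non-terminals goes back to \cite{EFKN09,KN16}, and completing a matching on the terminals is the approach of \cite{EFKN09,KN16,CTZ24}. Our decomposition of $OPT$ is a rooted relative of the Steiner tree formulation in \cite{BFGMRS14,BGJ20}. Local search for set packing by bounded exchanges was analyzed by Hurkens and Schrijver \cite{HS89} and, with weights, by Arkin and Hassin \cite{AH98}. Guiding it by a modified objective appears in \cite{B00} and, for weighted $\TAP$, in \cite{TZ22}. The update rule for the prices is due to Zinkevich \cite{Z03}.

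\subsection{Related Work}

With link weights, the best factors known to us are $1.5+\eps$ for $\CAP$ \cite{TZ23} and $1.49$ for $\TAP$ \cite{CDKS26}. Our analysis counts link ends and does not apply to that setting. Already unweighted $\TAP$ is APX-hard \cite{KKL04}, but the known lower bound is very close to $1$, and the optimal factor remains open. The running time of our algorithm is a polynomial of very large degree, which we have not tried to reduce.

\section{Set Packing and Connectivity Augmentation}\label{sec:packing}

This section relates $\CacAP$ to a packing problem (Section \ref{sec:reduction}) and describes a local search for the latter (Section \ref{sec:local}). The resulting factor is derived in Section \ref{sec:apx}.

An instance is \emph{$W$-wide} if it has a node $r$ such that every component of $G-r$ contains at most $W$ nodes of degree $2$ in $G$. We use two known results, both in the form stated in \cite[Section 2]{CTZ21}.

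\begin{lemma}[\cite{CTZ21}]\label{lem:wide}
Let $\alpha\ge1$ and $\delta>0$. A polynomial-time $\alpha$-approximation for $\frac{64(8+3\delta)}{\delta^2}$-wide instances yields a polynomial-time $\alpha(1+\delta)$-approximation for $\CacAP$.
\end{lemma}

\begin{lemma}[\cite{BFGMRS14,CTZ21}]\label{lem:fpt}
$\CacAP$ with nonnegative link costs can be solved exactly in time $3^q\,\mathrm{poly}(|V|)$, where $q$ is the number of nodes of degree $2$.
\end{lemma}

From now on we fix a constant $W$ and a feasible $W$-wide instance. The node sets $V_1,\dots,V_m$ of the components of $G-r$ are the \emph{blocks}. The nodes of degree $2$ other than $r$ are the \emph{terminals}, and they form the set $T$. A link is \emph{inner} if both its endpoints lie in one block, and \emph{outer} otherwise.

A \emph{cut} is a set $C\subseteq V\setminus\{r\}$ left by exactly two edges of $G$. A link \emph{covers} $C$ if it has exactly one endpoint in $C$. A set of links is feasible iff it covers all cuts.

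\begin{remark}\label{rem:cuts}
Every block is a cut, and every cut lies in one block. If two cuts intersect, their union and their intersection are cuts. The inclusion-minimal cuts are the sets $\{t\}$ with $t\in T$.
\end{remark}
The first statement is immediate, and the second follows from submodularity of the cut function. The third follows from the second, because any two nodes of a cactus are separated by a cut. In particular $m\le|T|$.

A link set \emph{secures} a node $v$ if it covers all cuts containing $v$.

\begin{remark}\label{rem:secure}
An outer link secures both its endpoints. If a link set contains the link $\{u,v\}$ and secures $u$, then it secures $v$.
\end{remark}

\subsection{A Reduction to Set Packing}\label{sec:reduction}

Block $V_i$ has a set $U_i$ of \emph{demands}: two demands $t$ and $\hat t$ for each terminal $t\in V_i$, and one further demand $v^\circ$ for each node $v\in V_i$. Let $U=\bigcup_iU_i$, and write $S_i=S\cap U_i$ for $S\subseteq U$. The following table says when a set $A\subseteq L$ \emph{serves} a demand. It also assigns to each demand a \emph{virtual link}.
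\[
\begin{array}{c|l|l}
\text{demand}&\text{served by $A$ if}&\text{virtual link}\\\hline
t& A\text{ secures }t&\{t,r\}\text{ of cost }0\\
\hat t& A\cup\{\ell\}\text{ secures $t$ for some }\ell\in L&\{t,r\}\text{ of cost }1\\
v^\circ& A\text{ secures }v&\{v,r\}\text{ of cost }0
\end{array}
\]
For $S'\subseteq U_i$, let $\opt_i(S')$ be the minimum cost of covering all cuts inside $V_i$ with links of $L$, at cost $1$ each, and virtual links of demands in $S'$. It can be computed by contracting $V\setminus V_i$ into $r$ and applying Lemma \ref{lem:fpt}.

\begin{definition}
A \emph{plan} is a set $S\subseteq U$ with $|S_i|\le 2|T\cap V_i|$ for all $i$. Its cost is
\[
c(S)=\sum_i c_i(S_i),\qquad\text{where}\quad c_i(S_i)=\max_{S'\subseteq S_i}\big(\opt_i(S')+|S'|\big).
\]
A \emph{bundle} is a set $e\subseteq U$ with $2\le|e|\le5$ such that some set of at most $|e|-1$ links serves all its demands. A \emph{state} $(S,M)$ consists of a plan $S$ and a family $M$ of disjoint bundles contained in $S$.
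\end{definition}
All bundles, and the cost of any plan, can be computed in polynomial time. Each bundle of a state saves one link.

\begin{lemma}\label{lem:state}
Given a state $(S,M)$, one can compute in polynomial time a feasible solution with at most $c(S)-|M|$ links.
\end{lemma}
\begin{proof}
Let $S'$ be the union of the bundles in $M$. A set $A$ of at most $|S'|-|M|$ links serves all of $S'$. For each block add a solution attaining $\opt_i(S'_i)\le c_i(S_i)-|S'_i|$. Since $A$ serves $S'$, we can drop the virtual links of cost $0$ and replace each one of cost $1$ by a link of $L$.
\end{proof}

We next derive a plan and a packing from a fixed optimal solution $OPT$. They are used only in the analysis.

An \emph{end} is a pair $(\ell,v)$ where $\ell\in OPT$ and $v$ is an endpoint of $\ell$. A \emph{core} of a link set $F$ is an inclusion-minimal cut among those not covered by $F$. Distinct cores of $F$ are disjoint (see Appendix \ref{app:reduction}).

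We maintain a set $F$, which initially consists of the inner links of $OPT$. Every core $K$ of $F$ has an \emph{anchor}. This is an end $(\ell,v)$ such that $\ell\notin F$, $v\in K$, and $OPT\setminus F$ secures $v$. We call $v$ the \emph{anchor node} and $\ell$ the \emph{anchor link} of $K$. Each \emph{initial} core is covered by an outer link of $OPT$, which provides its anchor. The next lemma is proved in Appendix \ref{app:reduction}.

\begin{lemma}\label{lem:split}
Let $K$ be a core of $F$ with $|K|>1$ and anchor node $v$. There is a link $\ell(K)\in F$ with both endpoints in $K$ such that:
\begin{enumerate}\itemsep0pt
\item[(a)] every link set that contains $\ell(K)$ and secures $v$ also secures both endpoints of $\ell(K)$;
\item[(b)] the cores of $F\setminus\{\ell(K)\}$ are those of $F$, with $K$ replaced by one or two proper subsets, each containing exactly one endpoint of $\ell(K)$.
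\end{enumerate}
\end{lemma}

As long as there is such a core $K$, we delete $\ell(K)$ from $F$. The new cores are the \emph{children} of $K$, and we anchor them at the ends of $\ell(K)$, as (a) allows. Let $F^*$ be the final set $F$.

The cores met in this process form a forest. Its roots are the initial cores, and its \emph{leaves} are the cores of $F^*$, which have the form $\{t\}$ with $t\in T$. Two cores are disjoint unless one is a descendant of the other. A core with one child is \emph{unary}, and a core with two is \emph{binary}. Let $n_1$ and $n_2$ be their numbers.

We give each terminal $t$ a \emph{main end}. If $\{t\}$ is a leaf, this is its anchor. Otherwise some link of $F^*$ covers $\{t\}$, and we take its end at $t$. The number of ends that are not main is
\begin{equation}\label{eq:x}
x:=2|OPT|-|T|\ \ge\ 2n_1+n_2 .
\end{equation}
Indeed, they include the anchors of all unary and binary cores and, for each unary $K$, the end of $\ell(K)$ that does not anchor its child.

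A non-binary core is its own only \emph{tip}. The tips of a binary core are the tips of its two children. To each tip $K$ of an initial core we associate a demand:
\begin{itemize}\itemsep0pt
\item $t$, if $K$ is the leaf $\{t\}$;
\item $\hat t$, if $K$ is unary and its child is the leaf $\{t\}$;
\item $v^\circ$ otherwise, where $v$ is the anchor node of $K$.
\end{itemize}
These tips are disjoint, so their demands are distinct. For each outer link of $OPT$ that is the anchor link of two initial cores, form the set of the demands of all tips of these two cores. Let $\calP$ be the resulting family of disjoint sets, and let
\[
B=\bigcup_{e\in\calP}e\ \cup\ \{t:\{t\}\text{ is a leaf}\}.
\]

\begin{lemma}\label{lem:reference}
$B$ is a plan with $c(B)\le|OPT|+|\calP|$, and every $e\in\calP$ with $|e|\le5$ is a bundle.
\end{lemma}
The proof is in Appendix \ref{app:reduction}.

\subsection{Set Packing via Local Search}\label{sec:local}

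Define the \emph{weight} of a set $e$ of demands by
\[
w(e)=6,\ 4,\ 2,\ 1\quad\text{for}\quad|e|=2,\ 3,\ 4,\ 5,\qquad\text{and}\qquad w(e)=0\quad\text{for}\quad|e|\ge6 .
\]
Fix the constants $\eps=10^{-8}$, $\Delta=24/\eps$ and $D=12W\cdot21^{\Delta}$. Given \emph{prices} $\lambda\in[0,1]^U$, the \emph{potential} of a state is
\[
\Phi(S,M)=\tfrac16w(M)-2c(S)+\lambda(S),
\]
where $w(M)=\sum_{e\in M}w(e)$ and $\lambda(S)=\sum_{a\in S}\lambda_a$. A \emph{move} leads from one state to another by changing $S_i$ for at most one $i$, and inserting or deleting at most $D$ bundles in total.

The local search starts from $(\emptyset,\emptyset)$ and makes moves that raise $\Phi$ by more than $\eps$ as long as there are any. It runs in polynomial time, since $|\Phi|$ and the number of possible moves are polynomially bounded. Its guarantee is proved in Appendix \ref{app:local}.

\begin{lemma}\label{lem:local}
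The final state $(S,M)$ satisfies
\[
2c(S)-2|M|\ \le\ 2c(B)-\sum_{e\in\calP}\frac{w(e)}6\big(2-|e\setminus S|\big)+\lambda(S)-\lambda(B)+2\eps|T| .
\]
\end{lemma}

The \emph{excess} of a solution $A$ is $\ex(A)=2(|A|-|OPT|)$. By \eqref{eq:x}, $A$ is a $5/4$-approximation iff $\ex(A)\le\frac14(|T|+x)$. Put
\[
\loss(e,S)=2-\frac{w(e)}6\big(2-|e\setminus S|\big).
\]
Lemmas \ref{lem:state}, \ref{lem:reference} and \ref{lem:local} together give the following.

\begin{corollary}\label{cor:local}
Given $\lambda$, one can compute in polynomial time a plan $S$ and a feasible solution $A$ with
$\ex(A)\le\sum_{e\in\calP}\loss(e,S)+\lambda(S)-\lambda(B)+2\eps|T|$.
\end{corollary}

\section{An Improved $\CacAP$ Approximation Algorithm}\label{sec:apx}

The algorithm returns the better of two solutions. The first comes from running the local search with a sequence of prices (Section \ref{sec:prices}), and the second from a maximum matching (Section \ref{sec:matching}). We combine their guarantees in Section \ref{sec:analysis}.

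\subsection{A Pricing Scheme}\label{sec:prices}

We summarize how the optimum uses a terminal $t$ by its \emph{role} $\pi(t)\in\{0,1,2,3,4\}$. The role is $0$ if $t\notin B$. It is $1$ if $\hat t\in B$; in this case $t$ belongs to $B$ but to no set of $\calP$. It is $2$ or $3$ if $t$ belongs to a set of $\calP$ of that size. All other terminals have role $4$.

Let $\rho=0.249$, and define the following constants for each role $j$.
\[
\begin{array}{c|ccccc}
j&0&1&2&3&4\\\hline
\kappa_j&0&1-2\rho&1&0.806&0.55\\
\gamma_j&0&0&1&2/3&1/3\\
\hat\gamma_j&0&3/4&0&0&0\\
\sigma_j&-1&-1&1&-1&-1
\end{array}
\]
Writing $[\cdot]$ for an indicator, the \emph{charge} of terminal $t$ in role $j$ is
\[
\ch_t(j,S)=\kappa_j-\gamma_j[t\in S]-\hat\gamma_j[\hat t\in S].
\]
Note that $\ch_t(4,S)>1/5$.

\begin{lemma}\label{lem:charge}
For every plan $S$, one has $\sum_{e\in\calP}\loss(e,S)\le\sum_{t\in T}\ch_t(\pi(t),S)+\rho x$.
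\end{lemma}
\begin{proof}
For the demands in the sets of $\calP$, let
\[
d(t)=\ch_t(\pi(t),S),\qquad d(\hat t)=\ch_t(1,S)+2\rho=1-\tfrac34[\hat t\in S],\qquad d(v^\circ)=1 .
\]
We first show that every $e\in\calP$ satisfies
\begin{equation}\label{eq:perset}
\loss(e,S)\le\sum_{a\in e}d(a)+(|e|-2)\rho .
\end{equation}
Let $j=\min\{|e|,4\}$ and $s=|e\cap S|$. Each $a\in e$, whatever its kind, has $d(a)\ge\kappa_j-\gamma_j[a\in S]$. So the right-hand side is at least $|e|\kappa_j-\gamma_js+(|e|-2)\rho$, and \eqref{eq:perset} can be read off the following table.
\[
\begin{array}{c|ccccc}
|e|&2&3&4&5&\ge6\\\hline
\loss(e,S)&2-s&8/3-2s/3&8/3-s/3&5/2-s/6&2\\
\text{right-hand side}\ \ge&2-s&2.667-2s/3&2.698-s/3&3.497-s/3&6/5+4\rho
\end{array}
\]

Now give a budget of $\rho$ to each binary core, $2\rho$ to each unary core, and $\ch_t(\pi(t),S)$ to each terminal. By \eqref{eq:x}, it is enough to pay the right-hand sides of \eqref{eq:perset} from these budgets.

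The term $(|e|-2)\rho$ is paid by the $|e|-2$ binary cores above the tips that define $e$. The term $d(t)$ is paid by $t$. The term $d(\hat t)$ equals the budget of $t$ plus that of the unary parent of $\{t\}$.

The term $d(v^\circ)=1$ is paid by the subtree rooted at the unary tip $K$ of $v^\circ$. The terminals of the leaves below $K$ have role $4$ and lie in no set of $\calP$. The child of $K$ is not a leaf. If it is unary, the subtree has budget at least $4\rho+\frac15>1$. If it is binary, the subtree has budget at least $3\rho+\frac25>1$.

No budget is used twice. The unused terminals have role $0$ or $4$, so all unused budgets are nonnegative.
\end{proof}

The algorithm does not know the roles, so it learns them. It takes as a parameter a vector $\beta\in\mathbb{Q}^T$ with $|\beta_t|\le0.00035$, which will be supplied by Section \ref{sec:matching}. For each terminal $t$ it keeps a probability vector $z_t$ on the five roles, initially uniform. It repeats the following steps for $N=90/\eps^2$ rounds.
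\begin{enumerate}\itemsep0pt
\item Set $\lambda_t=\sum_jz_{t,j}\gamma_j$ and $\lambda_{\hat t}=\sum_jz_{t,j}\hat\gamma_j$ for each $t\in T$. All other prices are $0$.
\item Compute $S$ and $A$ as in Corollary \ref{cor:local}.
\item For each $t\in T$, define the payoff vector $u_t$ by
\[
u_{t,j}=\ch_t(j,S)+\lambda_t\big([t\in S]-[j\ne0]\big)+\lambda_{\hat t}\big([\hat t\in S]-[j=1]\big)+\beta_t\sigma_j .
\]
Replace $z_t$ by the Euclidean projection of $z_t+\eta u_t$ onto the probability simplex, where $\eta=\eps/45$.
\end{enumerate}
Let $APX_1$ be the smallest solution found. The prices are chosen so that $S$ cancels from the inner product $\langle z_t,u_t\rangle$. What remains is a quadratic function of $z_t$, which we bound in Appendix \ref{app:omitted}.

\begin{claim}\label{claim:quadratic}
In every round and for every $t\in T$, one has $\langle z_t,u_t\rangle\le\frac14+2.9\cdot10^{-6}$.
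\end{claim}

\begin{lemma}\label{lem:apx1}
$\ex(APX_1)\le\left(\frac14+3\cdot10^{-6}\right)|T|+\rho x-\sum_{t\in T}\beta_t\sigma_{\pi(t)}$.
\end{lemma}
\begin{proof}
We have $[t\in B]=[\pi(t)\ne0]$ and $[\hat t\in B]=[\pi(t)=1]$. By Corollary \ref{cor:local} and Lemma \ref{lem:charge}, every round therefore satisfies
\begin{equation}\label{eq:round}
\ex(APX_1)\le\sum_{t\in T}\big(u_{t,\pi(t)}-\beta_t\sigma_{\pi(t)}\big)+\rho x+2\eps|T| .
\end{equation}
We now use the regret argument of \cite{Z03}. Fix $t$, and let $z^*$ be the unit vector of role $\pi(t)$. All payoffs lie in $[-3,3]$, so $\|u_t\|^2\le45$. Projection does not increase the distance to $z^*$. Hence one round changes $\|z_t-z^*\|^2$ by at most
\[
2\eta\big(\langle z_t,u_t\rangle-u_{t,\pi(t)}\big)+45\eta^2 .
\]
This squared distance always lies in $[0,2]$. It follows that the average of $u_{t,\pi(t)}-\langle z_t,u_t\rangle$ over the rounds is at most $\frac1{\eta N}+\frac{45\eta}2=\eps$. Averaging \eqref{eq:round} and applying Claim \ref{claim:quadratic} proves the lemma, since $3\eps<10^{-7}$.
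\end{proof}

With $\beta=0$, this already gives the factor $1.250003$ on $W$-wide instances.

\subsection{A Second Solution from a Maximum Matching}\label{sec:matching}

The bound of Claim \ref{claim:quadratic} is nearly attained only if a terminal has role $2$ about half of the time, that is, if $\sigma$ averages to about $0$. The next solution is better in that situation, because $\frac7{30}<\frac14$.

\begin{lemma}\label{lem:apx2}
One can compute in polynomial time a feasible solution $APX_2$ and a vector $\alpha\in\mathbb{Q}^T$ with $|\alpha_t|\le\frac{31}{30}$ such that
\[
\ex(APX_2)\le\frac7{30}|T|+\frac{16}5x+\sum_{t\in T}\alpha_t\sigma_{\pi(t)} .
\]
\end{lemma}
\begin{proof}
Let $H$ be the graph on $T$ formed by the outer links between terminals. By the Gallai--Edmonds theorem \cite{LP86}, we can compute a set $T_0\subseteq T$ with three properties. The even components of $H-T_0$ have perfect matchings. Each odd component has a perfect matching after deleting any one of its nodes. Finally, $T_0$ can be matched to distinct odd components.

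Take a maximum matching between $T_0$ and the one-node components. Along augmenting paths, enlarge it to a matching of all of $T_0$ to distinct odd components; matched components stay matched. Call the unmatched odd components \emph{free}. By K\H{o}nig's theorem we can compute a set $I$ of isolated nodes of $H-T_0$, with neighborhood $J\subseteq T_0$ in $H$, such that at most $|I|-|J|$ free components have one node. A free component with three nodes is a triangle, so its nodes lie in three different blocks.

Let $X$ contain one node of each free component. Then $H$ has a matching $M$ whose node set is $T\setminus X$, and $M$ secures these nodes. Completing each block optimally gives a feasible solution of size at most
\[
\Gamma(X)=\frac{|T|-|X|}2+\sum_i\opt_i\big((T\setminus X)\cap V_i\big).
\]
Call an inner link of $OPT$ \emph{pure} if both its ends are main. Pure links have pairwise disjoint endpoints. Let $q(X)$ be the number of pure links with both endpoints in $X$. Block $V_i$ can be completed by those links of $OPT$ that have an endpoint in $V_i\setminus(T\setminus X)$. There are at most $x+|X|$ ends outside $T\setminus X$, so the sum in $\Gamma(X)$ is at most $x+|X|-q(X)$. Thus
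\begin{equation}\label{eq:gamma}
2\big(\Gamma(X)-|OPT|\big)\le x+|X|-2q(X).
\end{equation}

Call a terminal \emph{regular} if the link carrying its main end has two main ends. At most $x$ terminals are irregular. If that link is an outer link $\{t,t'\}$ and $t$ is regular, then $\{t\}$ and $\{t'\}$ are initial cores anchored at it. In this case both terminals have role $2$ and are adjacent in $H$. Conversely, a terminal of role $2$ forms an initial core, so its main end is on an outer link. Hence a regular terminal has role $2$ iff it is not an endpoint of a pure link.

We choose $X$ at random. Order the blocks uniformly at random, and from each free triangle take the node whose block comes first. From each other free component take a uniformly random node, independently of all other choices. Let $X'$ be $X$ without the one-node components. A node of a free triangle lies in $X'$ with probability $\frac13$, and any other terminal with probability at most $\frac15$. Set $\alpha'_t=\frac1{10}$ for nodes of free triangles and $\alpha'_t=-\frac1{30}$ for all other terminals. We claim that
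\begin{equation}\label{eq:large}
E\big[|X'|-2q(X')\big]\le\sum_{t\in T}\Big(\frac7{30}+\alpha'_t\sigma_{\pi(t)}\Big)+\frac x5 .
\end{equation}

A terminal $t$ on no pure link contributes $\Pr[t\in X']\le\frac7{30}+\alpha'_t$ to the left-hand side. If $t$ is regular, this bound is its term on the right. If $t$ is irregular, it exceeds that term by at most $\frac15$.

The two endpoints of a pure link together contribute the probability that exactly one of them is in $X'$. Their terms on the right are $\frac2{15}$ for a node of a free triangle and $\frac4{15}$ for any other node. There are three cases.
\begin{itemize}\itemsep0pt
\item Both lie in free triangles. They share a block, and both are chosen if this block comes first among at most five. The contribution is at most $\frac23-\frac25=\frac2{15}+\frac2{15}$.
\item Exactly one lies in a free triangle. The two events are independent, so the contribution is at most $\frac13+\frac13\cdot\frac15=\frac2{15}+\frac4{15}$.
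\item Neither does. The contribution is at most $\frac25<\frac4{15}+\frac4{15}$.
\end{itemize}
This proves \eqref{eq:large}.

The regular terminals of role $2$ in $I$ are joined by $OPT$ to distinct terminals of role $2$ in $J$. So $I$ contains at most $x$ more terminals of role $2$ than $J$ does. Since $1=2[j=2]-\sigma_j$ for every role $j$, we get
\begin{equation}\label{eq:single}
|X\setminus X'|\le|I|-|J|\le\sum_{t\in J}\sigma_{\pi(t)}-\sum_{t\in I}\sigma_{\pi(t)}+2x .
\end{equation}
Put $\alpha_t=\alpha'_t+[t\in J]-[t\in I]$. As $q(X)\ge q(X')$, inequalities \eqref{eq:gamma}--\eqref{eq:single} give the required bound in expectation.

The size of $X$ is fixed. Each term $\opt_i$ in $\Gamma(X)$ depends only on the relative order of at most $2W+1$ blocks and on at most $W$ further choices. We can therefore fix the order position by position, and then the other choices, by the method of conditional expectations. This finds in polynomial time a set $X$ for which $\Gamma(X)$ is at most its expectation.
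\end{proof}

\subsection{Analysis of the Approximation Factor}\label{sec:analysis}

It remains to cancel the terms that depend on the unknown roles.

\begin{proof}[Proof of Theorem \ref{thr:main}]
Given a $W$-wide instance, compute $APX_2$ and $\alpha$ by Lemma \ref{lem:apx2}. Let $\theta=1/3000$, and compute $APX_1$ with $\beta=\theta\alpha$. This is allowed since $\frac{31}{30}\theta<0.00035$. Let $APX$ be the smaller of the two solutions. By Lemmas \ref{lem:apx1} and \ref{lem:apx2},
\begin{align*}
(1+\theta)\ex(APX)&\le\ex(APX_1)+\theta\ex(APX_2)\\
&\le\Big(\frac14+3\cdot10^{-6}+\frac{7\theta}{30}\Big)|T|+\Big(\rho+\frac{16\theta}5\Big)x\ \le\ 0.250081\,(|T|+x).
\end{align*}
We have $0.250081/(1+\theta)<\frac14-2\cdot10^{-6}$ and $|T|+x=2|OPT|$. Hence $|APX|\le(\frac54-2\cdot10^{-6})|OPT|$. The theorem follows from Lemma \ref{lem:wide} with $\delta=5\cdot10^{-7}$.
\end{proof}

\appendix

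\section{Omitted Proofs from Section \ref{sec:apx}}\label{app:omitted}

\begin{proof}[Proof of Claim \ref{claim:quadratic}]
We drop the index $t$. Let $s=z_1$ and $p=z_2+z_3+z_4$. Put $\kappa'_2=1+2\beta$, $\kappa'_3=\kappa_3$ and $\kappa'_4=\kappa_4$. By the choice of the prices, the terms with $[t\in S]$ and $[\hat t\in S]$ cancel, and
\[
\langle z,u\rangle=\sum_{j=2}^4z_j\big(\kappa'_j-\gamma_j(p+s)\big)+0.502\,s-\tfrac34s^2-\beta .
\]
For some $j\in\{2,3,4\}$, the sum is at most
\[
p\,(\kappa'_j-\gamma_js-\gamma_jp)\le\frac{(\kappa'_j-\gamma_js)^2}{4\gamma_j}.
\]
We substitute this bound, maximize over $s$, and use $|\beta|\le0.00035$. In the three cases, $\langle z,u\rangle$ is at most
\begin{align*}
j=2:\quad&\tfrac14+\beta^2+(0.002-\beta)s-\tfrac12s^2\le\tfrac14+\beta^2+\tfrac12(0.002-\beta)^2<\tfrac14+2.9\cdot10^{-6},\\
j=3:\quad&0.2437+0.099\,s-\tfrac7{12}s^2-\beta\le0.2437+0.0043+0.00035<\tfrac14,\\
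j=4:\quad&0.2269+0.227\,s-\tfrac23s^2-\beta\le0.2269+0.0194+0.00035<\tfrac14.\qedhere
\end{align*}
\end{proof}

\section{Details on the Reduction to Set Packing}\label{app:reduction}

A link that covers the intersection of two cuts covers one of them. So if two intersecting cuts are not covered by $F$, neither is their intersection. Consequently, a core of $F$ is contained in every cut that it meets and that $F$ does not cover. In particular, distinct cores are disjoint. Also, each cut properly contained in a core $K$ is covered by a link of $F$, and this link has both endpoints in $K$.

\begin{proof}[Proof of Lemma \ref{lem:split}]
By Remark \ref{rem:cuts}, $K$ properly contains a cut, so some link of $F$ lies inside $K$.

Suppose that for every such link $\ell$ there is a cut $C_\ell$ that contains both endpoints of $\ell$ but not $v$. Intersecting with $K$, we may assume $C_\ell\subseteq K\setminus\{v\}$. Let $C$ be an inclusion-maximal cut inside $K\setminus\{v\}$. It is covered by some $\ell\in F$ inside $K$. Then $C\cup C_\ell$ is a larger cut inside $K\setminus\{v\}$, a contradiction.

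Hence there is a link $\ell=\ell(K)\in F$ inside $K$ such that every cut containing both its endpoints contains $v$. The cuts containing just one endpoint are covered by $\ell$ itself, and (a) follows.

Let $F'=F\setminus\{\ell\}$. The cores of $F$ other than $K$ remain cores of $F'$, since their proper subcuts are covered by links inside them. Let $C$ be any other core of $F'$; at least one exists, because $K$ contains one. If $\ell$ does not cover $C$, then $C$ is a core of $F$, so $C=K$. If $\ell$ covers $C$, then $C$ meets $K$, so it is a proper subset of $K$. There are at most two cores of the latter kind, since cores are disjoint.

It remains to exclude that $K$ is a core of $F'$. In that case $F$ and $F'$ have the same cores. Every cut not covered by $F'$ then contains an anchor node, and so is covered by $OPT\setminus F$. Thus $OPT\setminus\{\ell\}$ is feasible, contradicting optimality.
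\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:reference}]
The tips of the initial cores are disjoint cuts, and each contains a terminal. Hence $|B_i|\le2|T\cap V_i|$, and $B$ is a plan.

Let $e\in\calP$. Take the outer link that defines $e$, and the links $\ell(K)$ of the $|e|-2$ binary cores above its tips. By Remark \ref{rem:secure} and Lemma \ref{lem:split}(a), these $|e|-1$ links secure the anchor nodes of all these tips. If a tip $K$ has demand $\hat t$, then adding $\ell(K)$ secures $t$. So all demands of $e$ are served, and $e$ is a bundle if $|e|\le5$.

To bound $c(B)$, fix a block $V_i$ and a set $S'\subseteq B_i$. We consider only cores inside $V_i$, and let $F_i^*$ be the set of links of $F^*$ inside $V_i$. Each demand of $B_i$ corresponds to its own non-binary core: $t$ to the leaf $\{t\}$, and $\hat t$ or $v^\circ$ to a unary tip. Call a core \emph{open} if none of its tips corresponds to a demand in $S'$.

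Let $A$ consist of $F^*_i$, the virtual links of cost $0$ of the demands in $S'$, and the anchor links of all open cores. We make one exception: if $\{t\}$ is open and $\hat t\in S'$, we use the virtual link of $\hat t$ instead of the anchor link of $\{t\}$.

The two children of an open binary core are open and have the same anchor link. So the cost of $A\setminus F_i^*$ is at most the number of open cores minus the number of open binary cores. If $V_i$ contains $\nu_i$ non-binary cores, this difference is $\nu_i-|S'|$.

We show below that $A$ covers all cuts inside $V_i$. This gives $c_i(B_i)\le|F_i^*|+\nu_i$. If there are $n_0$ initial cores, the forest has $n_0+n_2$ leaves, and so
\[
c(B)\le(|F^*|+n_1+n_2)+n_0 .
\]
The term in parentheses is the number of inner links of $OPT$, and $n_0$ is at most the number of its outer links plus $|\calP|$. Hence $c(B)\le|OPT|+|\calP|$.

It remains to check that $A$ covers the cuts inside $V_i$. Call a core $K$ \emph{done} if $A$ secures $t$ for every leaf $\{t\}\subseteq K$. In this case $A$ secures every node of $K$. Indeed, let $C$ be a cut that meets $K$ and is not covered by $F^*$. Then $C\cap K$ is not covered by $F^*$ either, so it contains a leaf, and $A$ covers $C$.

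We prove the following by induction from the leaves upwards: \emph{if $K$ is not open, or if $A$ secures its anchor node, then $K$ is done.} This is clear for a leaf. It is also clear if $K$ corresponds to a demand $\hat t\in S'$, since $A$ then contains a virtual link $\{t,r\}$. Two cases remain.
\begin{itemize}\itemsep0pt
\item $A$ secures the anchor node of $K$. This includes the case where $K$ corresponds to some $v^\circ\in S'$. If a child of $K$ is open, then $\ell(K)\in A$, and by Lemma \ref{lem:split}(a) its anchor node is secured. So all children are done by induction.
\item $K$ is binary and not open. Then one child is not open, hence done, and $A$ secures the endpoint of $\ell(K)$ inside it. If the other child is open, then $\ell(K)\in A$, and by Remark \ref{rem:secure} its anchor node is secured. So both children are done.
\end{itemize}
The anchor node of an open initial core is secured by its anchor link, which is outer. Hence all initial cores are done. Every cut inside $V_i$ that $F_i^*$ does not cover contains a leaf, and is therefore covered by $A$.
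\end{proof}

\section{Details on the Local Search}\label{app:local}

Here we prove Lemma \ref{lem:local}. Let $(S,M)$ be the final state. Among the sets of $\calP$ of size at most $5$, let $\calA$ consist of those contained in $S$. Let $\calN_i$ consist of those with exactly one demand outside $S$, this demand being in $U_i$, and let $\calN=\bigcup_i\calN_i$. All other sets contribute at most $0$ to the following sum, so
\begin{equation}\label{eq:AN}
\sum_{e\in\calP}w(e)\big(2-|e\setminus S|\big)\le2w(\calA)+w(\calN).
\end{equation}
We treat $M$ and $\calA$ as disjoint, making two copies of a bundle that occurs in both. For a vector $y$ indexed by demands, we write $y(Z)=\sum_{a\in Z}y_a$.

\paragraph{Exchanges.}
For a nonnegative integer vector $\mu$ indexed by $M\cup\calA$, let
\[
\net(\mu)=\sum_{e\in M}w(e)\mu(e)-\sum_{f\in\calA}w(f)\mu(f).
\]
Call $\mu$ \emph{closed} if $\mu(e)\ge\mu(f)$ whenever $e\in M$ and $f\in\calA$ intersect.

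A closed $0/1$ vector with $\|\mu\|_1\le D$ describes a move: delete its bundles in $M$ and insert its bundles in $\calA$. This changes $\Phi$ by $-\net(\mu)/6$. As $\net(\mu)$ is an integer and $\eps<1/6$, we get $\net(\mu)\ge0$. A general closed vector is the sum of the indicator vectors of its level sets, and these are closed. So if $\bar\mu$ denotes the indicator vector of the support of $\mu$, then
\begin{equation}\label{eq:closed}
\net(\mu)\ge\net(\bar\mu)\ge0\qquad\text{for all closed $\mu$ with }\|\mu\|_1\le D .
\end{equation}

\paragraph{Costs and gains of demands.}
For $a\in S$ and $0\le h\le\Delta$ we define integers $y^h_a$ and $g^h_a$. Informally, $y_a$ is the cost of releasing $a$ from $M$, and $g_a$ is what $\calA$ can gain once $a$ is released. Start with $g^0=0$, and let
\begin{align*}
y^h_a&=w(e)-g^h(e\setminus\{a\})&&\text{if }a\in e\in M,\\
g^{h+1}_a&=\max\big\{0,\ w(f)-y^h(f\setminus\{a\})\big\}&&\text{if }a\in f\in\calA .
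\end{align*}
Set $y^h_a=0$ if $a$ is in no bundle of $M$, and $g^{h+1}_a=0$ if it is in no bundle of $\calA$. By induction, $g^h_a$ is nondecreasing in $h$ and $y^h_a$ is nonincreasing.

These numbers are realized by vectors. With $\chi_e$ denoting a unit vector, let $G^0_a=0$ and
\[
Y^h_a=\chi_e+\sum_{b\in e\setminus\{a\}}G^h_b\quad\text{if }a\in e\in M,\qquad
G^{h+1}_a=\chi_f+\sum_{b\in f\setminus\{a\}}Y^h_b\quad\text{if }a\in f\in\calA,\ g^{h+1}_a>0 .
\]
In all other cases these vectors are $0$. By induction, $\net(Y^h_a)=y^h_a$ and $\net(G^h_a)=-g^h_a$, and both vectors have $1$-norm at most $21^h$.

Let $a'$ be a common demand of $e'\in M$ and $f'\in\calA$. The same induction shows that
\[
Y^h_a(e')-Y^h_a(f')\ge[a=a']\qquad\text{and}\qquad G^h_a(e')-G^h_a(f')\ge-[a=a'] .
\]
For the first inequality, $\chi_e$ contributes $[a'\in e]$ and the sum contributes at least $-[a'\in e\setminus\{a\}]$. For the second, $\chi_f$ contributes $-[a'\in f]$ and the sum at least $[a'\in f\setminus\{a\}]$. Thus $Y^h_a$ and $Y^h_a+G^h_a$ are closed, and \eqref{eq:closed} gives
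\[
0\le g^h_a\le y^h_a\le6 .
\]

As $|S|\le2|T|$, there is an $h<\Delta$ for which $g^{h+1}$ and $g^h$ differ on at most $12|T|/\Delta$ demands. Fix this $h$, and write $y=y^h$ and $g=g^h$. Call $f\in\calA$ \emph{stable} if $g^{h+1}$ and $g^h$ agree on $f$. At most $12|T|/\Delta$ bundles of $\calA$ are not stable.

\paragraph{Payments.}
Each $a\in S$ carries a payment $p_a=y_a+g_a+\tau_a$, where
\[
\tau_a=\begin{cases}
+1&\text{if }(y_a,g_a)\in\{(1,0),(2,0)\},\\
-1&\text{if }(y_a,g_a)\in\{(6,5),(6,4)\},\\
0&\text{otherwise.}
\end{cases}
\]
Note that $p_a\ge y_a\ge0$, and that $p_a=0$ if $a$ is in no bundle of $M$.

\begin{claim}\label{claim:pay}
Every $e\in M$ has $p(e)\le12$.
\end{claim}
\begin{proof}
Let $\xi=w(e)-g(e)$. Then $y_a=\xi+g_a$ for all $a\in e$. Hence $0\le\xi\le w(e)$ and
\[
y(e)+g(e)=2w(e)+(|e|-2)\xi .
\]
A demand $a\in e$ can have $\tau_a=1$ only if $g_a=0$ and $\xi\in\{1,2\}$.

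If $|e|=2$, then $y(e)+g(e)=12$. If one demand has $\tau=1$, the other has $(y,g)=(6,6-\xi)$ and thus $\tau=-1$.

If $|e|=3$, then $y(e)+g(e)=8+\xi\le12$. When $\xi\in\{1,2\}$ we have $g(e)>0$, so at most two demands have $\tau=1$, and $p(e)\le8+2+2$.

If $|e|=4$, then $p(e)\le4+4+4$. If $|e|=5$, then $p(e)\le2+3+5$.
\end{proof}

\begin{claim}\label{claim:receive}
Every stable $f\in\calA$ has $p(f)\ge2w(f)$.
\end{claim}
\begin{proof}
Let $\xi=y(f)-w(f)$. By stability, $g_a=\max\{0,y_a-\xi\}$ for all $a\in f$. Since $g_a\le y_a$, we have $\xi\ge0$. Moreover,
\begin{equation}\label{eq:f}
y(f)+g(f)=2w(f)+2\xi-\sum_{a\in f}\min\{y_a,\xi\}.
\end{equation}

If $f=\{a,b\}$, then $g_a=6-y_b$ and $g_b=6-y_a$, so $y(f)+g(f)=12$. If one demand has $\tau=-1$, the other has $\tau=1$.

Now let $|f|\ge3$. If some $\tau_a=-1$, then $p_a\ge9>2w(f)$. So assume $\tau\ge0$ on $f$. The claim holds if $y(f)\ge2w(f)$, and by \eqref{eq:f} also if $\xi=0$ or at most two of the $y_a$ are positive. In the remaining case, $\xi\ge1$, at least three $y_a$ are positive, and $y(f)\le2w(f)-1$.

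This is impossible for $|f|=5$. For $|f|=4$, it forces three demands with $(y,g)=(1,0)$, and $p(f)\ge6$. For $|f|=3$, identity \eqref{eq:f} gives $y(f)+g(f)\ge8-\min_{a\in f}y_a$. If the minimum is $1$, the demand attaining it has $\tau=1$. Otherwise the values of $y$ are $(2,2,2)$ or $(2,2,3)$, so $\xi\ge2$ and at least two demands have $\tau=1$. In both cases $p(f)\ge8$.
\end{proof}

Let $Z_i$ consist of $S_i\setminus B_i$ and of all demands of $S$ that lie in a bundle of $\calN_i$. The sets $Z_i$ are disjoint from one another and from the bundles of $\calA$. Let $Z$ be their union. The bundles that are not stable contribute at most $12\cdot12|T|/\Delta=6\eps|T|$ to $2w(\calA)$. So Claims \ref{claim:pay} and \ref{claim:receive} give
\begin{equation}\label{eq:count}
12|M|\ \ge\ p(S)\ \ge\ 2w(\calA)+y(Z)-6\eps|T| .
\end{equation}

\paragraph{Changing the plan of one block.}
Fix $i$. We have $|\calN_i|\le|B_i|\le2W$, and so $|Z_i|\le10W$. The vector $\mu=\sum_{a\in Z_i}Y^h_a$ is closed, with $\net(\mu)=y(Z_i)$ and $\|\mu\|_1\le10W\cdot21^\Delta$. Let $R\subseteq M$ and $Q\subseteq\calA$ form its support. By \eqref{eq:closed}, $w(R)-w(Q)\le y(Z_i)$.

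The family $R$ contains every bundle of $M$ that meets $Z_i$ or a bundle of $Q$. The bundles of $Q\cup\calN_i$ are disjoint and lie in $(S\setminus U_i)\cup B_i$. Therefore
\[
\big((S\setminus U_i)\cup B_i,\ (M\setminus R)\cup Q\cup\calN_i\big)
\]
is a state, and it is reached from $(S,M)$ by one move. This move raises $\Phi$ by at most $\eps$, so
\[
\tfrac16\big(w(\calN_i)-y(Z_i)\big)-2c_i(B_i)+2c_i(S_i)+\lambda(B_i)-\lambda(S_i)\le\eps .
\]
We sum over the $m\le|T|$ blocks and use \eqref{eq:count} to eliminate $y(Z)$. This yields
\[
2c(S)-2|M|\le2c(B)-\tfrac16\big(2w(\calA)+w(\calN)\big)+\lambda(S)-\lambda(B)+2\eps|T| .
\]
Together with \eqref{eq:AN}, this proves Lemma \ref{lem:local}. \qed

\end{document}
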